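\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[left=3.2cm,right=3.2cm,top=3cm,bottom=3cm]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\pa}{\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Completeness of the K\"ahler--Einstein Metric\\ on a Stein Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
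\maketitle

\begin{abstract}
The usual way to look for a negative K\"ahler--Einstein metric on a Stein manifold is to solve a Monge--Amp\`ere equation, with infinite boundary values, on larger and larger subdomains. Every approximation is complete, but completeness does not in general survive a locally uniform limit. We show that here it always does: the limit is smooth and complete on the set where its volume form is nonzero. In particular, a Stein manifold carries a complete K\"ahler metric with $\Ric(\omega)=-\omega$ if and only if it carries a Hermitian metric, complete or not, with $\Ric(\omega)\leq-\omega$. The proof treats the exhaustion as an evolution with a running cost, and bounds from below the cost of bringing a point in from infinity.

Keywords: K\"ahler--Einstein metric, Stein manifold, completeness, explosive boundary condition, heat kernel.

MSC 2020: 32Q20, 32Q28, 32W20, 53C55, 58J35.
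\end{abstract}

\section{Introduction}

A complex manifold carries at most one complete K\"ahler metric with $\Ric(\omega)=-\omega$. When it exists this metric is therefore a biholomorphic invariant, and plays the role which the Poincar\'e metric plays in dimension one. A Riemann surface has a Poincar\'e metric as soon as it has any conformal metric of curvature at most $-1$. In higher dimensions some convexity is also needed, as the punctured ball shows, and the natural question is whether the same statement holds for Stein manifolds.

The basic construction is due to Cheng and Yau \cite{CY80}. They obtained a complete K\"ahler--Einstein metric on each smoothly bounded strictly pseudoconvex domain, and treated more general domains by exhaustion. Along an exhaustion the volume forms decrease, and any metric with $\Ric(\omega)\leq-\omega$ bounds them from below. The difficulty is that the metrics themselves are not monotone, so that nothing obviously keeps the ends of the manifold at infinite distance. Mok and Yau \cite{MY83} overcame this for bounded domains of holomorphy. Their argument compares the limiting volume form with the Euclidean one, and so makes essential use of an ambient space in which the domain has a boundary.

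Later existence results typically obtain completeness by comparison with a complete metric which is given in advance. This is the case for Kobayashi \cite{Ko84}, who considers complements of divisors when the log canonical bundle is ample, and for Wu and Yau \cite{WY20}, who assume negatively pinched holomorphic sectional curvature; see also Huang, Lee and Tam \cite{HLT19}. The closest result to ours for Stein manifolds is that of Lee \cite{Lee}, which starts from a complete K\"ahler metric whose holomorphic sectional curvature has a negative upper bound. Where no such comparison is available one has had to settle for a weaker conclusion, such as the `almost complete' metrics of Tian and Yau \cite{TY87}. Uniqueness is better understood, also for the corresponding flows, for which we refer to the recent work of Huang and Peng \cite{HP26}. As far as we know, completeness on a general Stein manifold has remained open.

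In this paper we settle the question. We show that on any Stein manifold the approximating volume forms either tend to zero everywhere, or do so precisely on a closed pluripolar set, off which the metrics converge smoothly to a \emph{complete} K\"ahler--Einstein metric. The exceptional set is empty if and only if there is a Hermitian metric with $\Ric(\omega)\leq-\omega$. We assume no boundary, no bounded holomorphic functions and no complete comparison metric. The result holds equally for the twisted equation $\Ric(\omega)=-\omega+\theta$, with $\theta$ an arbitrary closed semipositive form.

Our strategy has a parallel in the work of Allan and Cohen \cite[Sections 4.2 and 5]{AC} on a Hamilton--Jacobi--Bellman equation arising in robust filtering. Their state trajectories may escape to infinity, but cannot come back from far away without accumulating running cost. This one-sided estimate makes the value function inherit an explosive boundary condition, and they exploit it by forcing a solution to blow up far away while leaving it unchanged on a given compact set. The K\"ahler--Einstein equation is also of Bellman type, and the exhaustion forces its solution to blow up far away. We regard the level of the exhaustion as time, and the decrease of the logarithm of the volume form at one base point as the running cost. What has to be proved is then that a point which enters the domain late cannot come near the base point with the cost that remains.

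In \cite{AC} the corresponding estimate is read off from an ODE. Here the velocity of the metric is the complex Hessian of a positive eigenfunction, which Ricci curvature does not control pointwise. We therefore measure the position of a point by the heat kernel in place of the distance. The velocity of the heat kernel is an average of a product of two Hessians, and this Bochner's formula does control. Integrating Bochner's formula against the heat kernel is a familiar device, used for instance by Colding and Naber \cite{CN12}. We were also guided by the pointwise bound of Bamler and Zhang \cite{BZ17} for the time derivative of a solution of the heat equation along Ricci flow. Variations of K\"ahler--Einstein metrics have been studied, with other aims, by Schumacher \cite{Sch12} and Choi \cite{Choi15}.

In Section~\ref{SecSetup} we recall the results we need and prove a comparison principle. The exhaustion is set up as an evolution in Section~\ref{SecReform}, and the key estimate for its heat kernels is established in Section~\ref{SecHeat}. Our main result, Theorem~\ref{ThmMain}, is proved in Section~\ref{SecComplete}, and Section~\ref{SecExamples} contains examples. Two standard local facts are collected in the appendix.

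\section{K\"ahler--Einstein metrics via a Bellman equation}\label{SecSetup}

Let $M$ be a connected Stein manifold of dimension $n\geq1$, and let $\theta$ be a smooth closed semipositive $(1,1)$-form on $M$. We consider the equation
\begin{equation}\label{eq:KE}
\Ric(\omega)=-\omega+\theta
\end{equation}
for a K\"ahler metric $\omega$, the case of main interest being $\theta=0$. For any Hermitian metric, $\Ric(\omega)=-\ddb\log\omega^n$ denotes the Chern--Ricci form.

Fix a proper holomorphic embedding $F\colon M\to\C^N$, and put
$$\psi=|F|^2,\qquad \eta=\ddb\psi,\qquad \chi=\theta-\Ric(\eta).$$
After a generic translation of $F$ we may assume that $\psi$ is a Morse function, so that it has finitely many critical values in any bounded interval. In terms of $u=\log(\omega^n/\eta^n)$, equation \eqref{eq:KE} says that
\begin{equation}\label{eq:MA}
\omega=\chi+\ddb u>0,\qquad (\chi+\ddb u)^n=e^u\eta^n.
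\end{equation}
As in Gaveau \cite{Ga77}, this may be written as the Bellman equation
$$u=\inf_{\alpha}\Big\{\tr_\alpha(\chi+\ddb u)+\log(\alpha^n/\eta^n)-n\Big\},$$
where $\alpha$ ranges over positive $(1,1)$-forms. This motivates our terminology, though we shall not need a stochastic representation of $u$.

\begin{definition}
A \emph{subsolution} on an open set $\Omega\subset M$ is a continuous function $\hat u\colon\Omega\to[-\infty,\infty)$ which, on the set where it is finite, is smooth and satisfies $\chi+\ddb\hat u>0$ and $(\chi+\ddb\hat u)^n\geq e^{\hat u}\eta^n$.
\end{definition}

We write $\Delta=\tr_\omega\ddb$, and scale the Riemannian metric associated with $\omega$ so that $\Delta$ is its Laplace--Beltrami operator. The condition $\Ric(\omega)\geq-\omega$, which holds for every solution of \eqref{eq:KE}, then means that the Riemannian Ricci curvature is at least $-1/2$. We denote by $d$ the distance, by $\mu$ the measure $\omega^n$, and by $V(x)$ the measure of the ball $B(x,1)$. The heat kernel with respect to $\mu$ is $p_t$, and $P_t$ is the heat semigroup. Throughout, $C$ denotes a positive constant depending \emph{only on $n$}, and $C_\lambda$ one depending only on $n$ and $\lambda$. Constants which may depend on other data are denoted by $K$.

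Suppose that $(\Omega,\omega)$ is a complete connected K\"ahler manifold with $\Ric(\omega)\geq-\omega$. We shall use the following classical facts.
\begin{enumerate}[(F1)]
\item (Yau \cite{Yau78}.) If $f\colon\Omega\to\C^N$ is holomorphic and $|f|^2<c$, then $-\ddb\log(c-|f|^2)\leq\omega$.
\item (Cheng and Yau \cite{CY75}.) If $h$ is harmonic on $B(x,1)$, then $|\nabla h|(x)\leq C\sup_{B(x,1)}|h|$. If $v>0$ and $\Delta v=v$ on $\Omega$, then $|\nabla v|\leq Cv$, so that $v(y)\leq e^{Cd(x,y)}v(x)$.
\item (Li and Yau \cite{LY86}, together with the Bishop--Gromov inequality.) Let $0<t\leq1$. If $t\geq1/2$ or $d(x,y)\geq1$, then
\begin{equation}\label{eq:upper}
p_t(x,y)+|\nabla_yp_t(x,y)|\leq CV(x)^{-1}e^{-d(x,y)^2/C}.
\end{equation}
Moreover, for all $x,y$ and all $\lambda>0$,
\begin{gather}
p_1(x,y)\geq C^{-1}V(x)^{-1}e^{-Cd(x,y)^2},\label{eq:lower}\\
V(x)\leq Ce^{Cd(x,y)}V(y),\qquad P_t\big(e^{\lambda d(x,\cdot)}\big)(x)\leq C_\lambda.\label{eq:moment}
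\end{gather}
\end{enumerate}
We also need the following existence theorem. Here $\B$ is the unit ball of $\C^n$, with Euclidean metric $\omega_E$.
\begin{enumerate}[(F1)]
\setcounter{enumi}{3}
\item (Cheng and Yau \cite[Section 4]{CY80}.) Let $\tilde\omega$ be a complete K\"ahler metric and $f$ a smooth function. Suppose that every point is the centre of a holomorphic chart, defined on $\B$, in which $\tilde\omega$ is equivalent to $\omega_E$, and in which $\tilde\omega$, $f$ and their derivatives of each order are bounded, all uniformly in the point. Then there is a smooth bounded $\phi$ such that $\tilde\omega+\ddb\phi$ is uniformly equivalent to $\tilde\omega$ and $(\tilde\omega+\ddb\phi)^n=e^{\phi+f}\tilde\omega^n$.
\end{enumerate}

The next result is the Schwarz lemma for volume forms of \cite{Yau78,MY83}. It imposes no growth condition because, as in \cite[Section 5]{AC}, a barrier can be made to explode far away without being altered near a given point. A metric on a disconnected set is called complete if it is complete on each component.

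\begin{lemma}\label{LemComp}
Let $u$ solve \eqref{eq:MA} on an open set $\Omega\subset M$, with $\omega$ complete. Then $\hat u\leq u$ for every subsolution $\hat u$ on $\Omega$. In particular, \eqref{eq:KE} has at most one complete solution on $\Omega$.
\end{lemma}

\begin{proof}
Let $w=\hat u-u$. Where $w>0$, the inequality of arithmetic and geometric means gives $\Delta w\geq n(e^{w/n}-1)\geq w^2/(2n)$. Fix $x\in\Omega$, $\varepsilon>0$ and $R\geq1$, and on $B(x,2R)$ define
$$W=\varepsilon\big(1+\Psi(d(x,\cdot)/R)\big),\qquad \Psi(s)=\frac{(s-1)_+^3}{(2-s)^3}.$$
Since $\Psi'+\Psi''\leq C(1+\Psi)^2$, the Laplacian comparison theorem gives $\Delta W\leq CW^2/(\varepsilon R)$ in the barrier sense. As $W$ explodes at the boundary of the relatively compact ball $B(x,2R)$, the function $w-W$ attains its supremum if this is positive. At such a maximum $W^2/(2n)<\Delta w\leq CW^2/(\varepsilon R)$, which is impossible for large $R$. Thus $w(x)\leq W(x)=\varepsilon$.
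\end{proof}

\section{Reformulation as an evolution problem}\label{SecReform}

For $c>\min\psi$ we define
$$\Omega_c=\{\psi<c\},\qquad \rho_c=-\log(c-\psi),\qquad \beta_c=\ddb\rho_c=\frac{\eta}{c-\psi}+i\pa\rho_c\wedge\bar\pa\rho_c.$$
The function $\rho_c$ is bounded below and proper on $\Omega_c$, and its gradient has length at most one in any metric which dominates $\beta_c$. Every such metric is therefore complete. The following is essentially contained in \cite{CY80,MY83}.

\begin{proposition}\label{PropExh}
For every $c>\min\psi$, equation \eqref{eq:KE} has a unique complete solution $\omega_c=\chi+\ddb u_c$ on $\Omega_c$. It satisfies $\omega_c\geq\beta_c$. Moreover, $u_{c'}\to u_c$ in $C^\infty_{\mathrm{loc}}(\Omega_c)$ as $c'\to c$, and $u_c>u_{c'}$ on $\Omega_c$ whenever $c<c'$.
\end{proposition}

\begin{proof}
Suppose first that $c$ is a regular value of $\psi$. Choose $A$ such that $\chi+A\eta\geq0$ on $\overline\Omega_c$, and set
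$$\tilde\omega=\chi+A\eta+(n+1)\beta_c,\qquad f=A\psi+(n+1)\rho_c+\log(\eta^n/\tilde\omega^n).$$
By Lemma~\ref{LemCharts} these satisfy the hypotheses of (F4). The function $u_c=A\psi+(n+1)\rho_c+\phi$ then solves \eqref{eq:MA}, the metric $\omega_c$ is complete, and (F1) applied to $F$ gives $\omega_c\geq\beta_c$.

Now let $c$ be arbitrary, and take regular values $c_j\to c$. By Lemma~\ref{LemInterior} and the bound $\omega_{c_j}\geq\beta_{c_j}$, a subsequence of $\omega_{c_j}$ converges in $C^\infty_{\mathrm{loc}}(\Omega_c)$. The limit solves \eqref{eq:KE} and dominates $\beta_c$, so it is complete, and it is unique by Lemma~\ref{LemComp}. Repeating this argument for an arbitrary sequence $c_j\to c$ gives the continuity in $c$.

Finally, for $c<c'$ the function $w=u_c-u_{c'}$ is nonnegative by Lemma~\ref{LemComp}. Since $w=\log(\omega_c^n/\omega_{c'}^n)$, it satisfies the linear elliptic equation
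\begin{equation}\label{eq:diff}
\int_0^1\tr_{s\omega_c+(1-s)\omega_{c'}}(\ddb w)\,\rd s=w.
\end{equation}
If $w$ vanished at a point then it would vanish on a component of $\Omega_c$, and $\omega_{c'}$ would be complete on that component. This is impossible, as the component has a boundary point in $\Omega_{c'}$.
\end{proof}

We attach the index $c$ to objects associated with $\omega_c$, writing $d_c$, $B_c$, $V_c$ and $p^c_t$. For $x\in\Omega_c$ we set $d_c(x,y)=\infty$ and $p^c_t(x,y)=0$ whenever $y\in M$ is not in the component of $\Omega_c$ containing $x$. Since $\omega_c\geq\beta_c$, we have
\begin{equation}\label{eq:distrho}
d_c(x,y)\geq|\rho_c(x)-\rho_c(y)|\qquad\text{for}\quad x,y\in\Omega_c.
\end{equation}
This bound is useful for fixed $c$, but its right-hand side tends to zero as $c\to\infty$. Our problem may now be stated as follows.

\vspace{8pt}
\noindent\textbf{Completeness problem.} \emph{Let
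\begin{equation}\label{eq:limit}
u=\lim_{c\to\infty}u_c\colon M\to[-\infty,\infty),\qquad Z=\{u=-\infty\}.
\end{equation}
Show that $Z$ is closed, and that $\chi+\ddb u$ is a smooth complete metric on $M\setminus Z$.}
\vspace{8pt}

Think of $c$ as time and of $x$ as the position of an observer. A point $y$ appears at infinity at time $\psi(y)$, after which its distance from $x$ evolves. We call $u_a(x)-u_b(x)$ the \emph{cost} of the time interval $[a,b]$. Thus $x\notin Z$ precisely when the total cost is finite.

\section{Properties of the heat kernel}\label{SecHeat}

\subsection{Relationship with the linearised equation}

Formally, $v=-\pa u_c/\pa c$ is a positive solution of $\Delta v=v$, and $\pa\omega_c/\pa c=-\ddb v$. We shall see that the resulting variation of $p_1(x,y)$ is
\begin{equation}\label{eq:Dv}
D_v(x,y)=J(x,y)+J(y,x)+\int p_{1/2}(x,\cdot)\,p_{1/2}(y,\cdot)\,v\,\rd\mu,
\end{equation}
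where
$$J(x,y)=\int_0^{1/2}P_s\big\langle\ddb v,\ddb p_{1-s}(y,\cdot)\big\rangle(x)\,\rd s.$$
We begin by estimating this expression, which involves only a single metric.

\begin{lemma}\label{LemUniv}
Let $(\Omega,\omega)$ be a complete connected K\"ahler manifold with $\Ric(\omega)\geq-\omega$, and let $v>0$ satisfy $\Delta v=v$. Then
$$|D_v(x,y)|\leq C\,v(x)\,p_1(x,x)\qquad\text{for all}\quad x,y\in\Omega.$$
\end{lemma}

\begin{proof}
Let $f_t$, for $1/2\leq t\leq1$, be a solution of the heat equation whose gradient grows at most exponentially, uniformly in $t$. We claim that
\begin{equation}\label{eq:Bochner}
\int_0^{1/2}P_s\big(|\nabla^2f_{1-s}|^2\big)(x)\,\rd s\leq C\,P_{1/2}\big(|\nabla f_{1/2}|^2\big)(x).
\end{equation}
Indeed, put $G_t=e^{-t}|\nabla f_t|^2$ and $H_t=P_{t-1/2}G_{1/2}-G_t$. Bochner's formula gives
$$(\pa_t-\Delta)H\geq2e^{-t}|\nabla^2f|^2.$$
As $H$ vanishes at $t=1/2$ and grows at most exponentially, the maximum principle, with barriers $\varepsilon e^{At}\cosh(\lambda d(x,\cdot))$, shows that $H\geq0$. By comparison with Dirichlet problems on an exhaustion, a nonnegative supersolution dominates the Duhamel integral of its source. Since $H_1\leq P_{1/2}G_{1/2}$, this proves \eqref{eq:Bochner}.

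By (F2) and \eqref{eq:upper}, we may apply \eqref{eq:Bochner} both to $f_t=e^tv$ and to $f_t=p_t(y,\cdot)$. From (F2) and \eqref{eq:moment} we have
$$P_{1/2}\big(v^2+|\nabla v|^2\big)(x)\leq Cv(x)^2.$$
For any $\lambda>0$ we have $e^{-d(y,z)^2/C}\leq C_\lambda e^{-\lambda d(x,y)}e^{\lambda d(x,z)}$, so that \eqref{eq:upper} and \eqref{eq:moment} give
$$P_{1/2}\big(p_{1/2}(y,\cdot)^2+|\nabla p_{1/2}(y,\cdot)|^2\big)(x)\leq C_\lambda V(y)^{-2}e^{-2\lambda d(x,y)}.$$
On a K\"ahler manifold $|\ddb f|\leq C|\nabla^2f|$. Applying the Cauchy--Schwarz inequality to each term of \eqref{eq:Dv}, with $x$ and $y$ interchanged in the second, we obtain
$$|D_v(x,y)|\leq C_\lambda e^{-\lambda d(x,y)}\bigg(\frac{v(x)}{V(y)}+\frac{v(y)}{V(x)}\bigg)\leq C_\lambda e^{(C-\lambda)d(x,y)}\frac{v(x)}{V(x)}.$$
It remains to take $\lambda=C$ and to use \eqref{eq:lower} on the diagonal.
\end{proof}

\subsection{Regularity in the parameter}

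Since the domains move, differentiating the heat kernel with respect to $c$ needs some justification. We shall work with one-sided differences, which avoids having to prove that $u_c$ is differentiable in $c$.

\begin{lemma}\label{LemCont}
Let $x\in\Omega_c$. As $c'\to c$, we have $p^{c'}_t(x,y)\to p^c_t(x,y)$ for every $(t,y)\in(0,1]\times M$, and the convergence holds in $C^\infty_{\mathrm{loc}}((0,1]\times\Omega_c)$.
\end{lemma}

\begin{proof}
By Proposition~\ref{PropExh}, $V_{c'}(x)$ is bounded away from zero for $c'$ near $c$. Let $\varepsilon>0$. By \eqref{eq:upper} and \eqref{eq:distrho} there is a regular value $b\in(\psi(x),c)$ such that $p^{c'}_t(x,\cdot)\leq\varepsilon$ outside $\Omega_b$, for all $t\leq1$ and all $c'$ near $c$. By the maximum principle, $p_t^{c'}(x,\cdot)$ differs by at most $\varepsilon$ from the Dirichlet heat kernel of $(\Omega_b,\omega_{c'})$, extended by zero. The latter depends continuously on the metric on $\overline\Omega_b$. This proves the pointwise convergence, and interior parabolic estimates give the rest.
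\end{proof}

\begin{proposition}\label{PropDini}
There is a constant $C_0$, depending only on $n$, with the following property. If $c$ is a regular value of $\psi$ and $x,y\in\Omega_c$, then, as $\delta\to0^+$,
$$\big|p_1^{c+\delta}(x,y)-p_1^c(x,y)\big|\leq C_0\,p_1^c(x,x)\big(u_c(x)-u_{c+\delta}(x)\big)+o(\delta).$$
\end{proposition}

\begin{proof}
We drop the index $c$, and use a prime for objects associated with $c'=c+\delta$. For small $\delta$, distinct components of $\Omega_c$ lie in distinct components of $\Omega_{c'}$. We may therefore suppose that $x$ and $y$ belong to the same component $\Omega$, as otherwise both kernels vanish. Put
$$w=u_c-u_{c'}>0,\qquad E=\{z\in\Omega:c-\psi(z)\geq\delta\}=\{z\in\Omega:\rho(z)\leq\log(1/\delta)\}.$$
In this proof $K$ may depend on $M,F,\theta,c,x$ and $y$, but not on $\delta$.

\emph{Step 1: rough bounds on $E$.} Consider the chart of Lemma~\ref{LemCharts} centred at a point of $E$. In this chart $c'-\psi\leq3(c-\psi)$, so that $\omega\geq\beta_c$ and $\omega'\geq\beta_{c'}\geq\beta_c/9$. By Lemma~\ref{LemInterior}, both metrics are uniformly equivalent to $\omega_E$ on $\frac12\B$, with uniformly bounded derivatives. In particular $\omega$, $\omega'$ and $\beta_c$ are uniformly equivalent on $E$. The Harnack inequality and Schauder estimates for \eqref{eq:diff} now give
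$$|\nabla w|+|\ddb w|\leq Kw\qquad\text{on}\quad E.$$
Following a gradient line of $\psi$ inwards to a fixed compact connected set, and using $\beta_c\leq K\eta/(c-\psi)^2$, we can join any $z\in E$ to $x$ by a path in $E$ of length at most $K(1+|\rho(z)|)$. Hence
\begin{equation}\label{eq:wrough}
w+|\ddb w|\leq Ke^{K\rho}\,w(x)\qquad\text{on}\quad E.
\end{equation}

For $0<s<1$ let $q_s=p_{1-s}(x,\cdot)$ and $q'_s=p'_s(y,\cdot)$. By \eqref{eq:distrho}, in the chart centred at $z\in E$ both $d(x,\cdot)$ and $d'(y,\cdot)$ are at least $\rho(z)-K$. If $\rho(z)$ is large, then in this chart both heat kernels extend by zero to solutions for negative times. Thus \eqref{eq:upper} and interior parabolic estimates give
\begin{equation}\label{eq:qrough}
\sum_{k=0}^2\big(|\nabla^kq_s|+|\nabla^kq'_s|\big)\leq Ke^{-\rho^2/K}\qquad\text{on}\quad E\cap\{\rho\geq K\},\quad\text{for}\quad 0<s<1.
\end{equation}

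\emph{Step 2: Duhamel's formula.} Let $\zeta=\zeta_0(\rho+\log\delta)$, where $\zeta_0$ is a fixed smooth function with values in $[0,1]$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Then $\zeta$ is supported in $E$, and its gradient and Laplacian are bounded by $K$ in both metrics. We have
$$\frac{\rd}{\rd s}\int\zeta q_sq_s'\,\rd\mu=\int\zeta q_s(\Delta'-\Delta)q'_s\,\rd\mu-\int q_s\big(q'_s\Delta\zeta+2\langle\nabla\zeta,\nabla q'_s\rangle\big)\,\rd\mu.$$
The measure $q_s\mu$ has mass at most one, and $\rho\geq\log(1/\delta)-1$ on the support of $\nabla\zeta$. By \eqref{eq:qrough}, the last integral is therefore $o(\delta)$, uniformly in $s$. Integrating by parts with respect to $\omega'$ instead, we find in the same way that
$$\frac{\rd}{\rd s}\int\zeta q_sq_s'\,\rd\mu'=\int\zeta q'_s(\Delta'-\Delta)q_s\,\rd\mu'+o(\delta).$$
We integrate the first identity over $(1/2,1)$ and the second over $(0,1/2)$, so that no derivative falls on a singular kernel. Note that $\int\zeta q_sq'_s\,\rd\mu\to p_1'(x,y)$ as $s\to1$, that $\int\zeta q_sq'_s\,\rd\mu'\to p_1(x,y)$ as $s\to0$, and that $\mu'=e^{-w}\mu$. It follows that
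\begin{equation}\label{eq:Duhamel}
p_1'(x,y)-p_1(x,y)=T_\delta+o(\delta),
\end{equation}
where
\begin{align*}
T_\delta={}&\int_{1/2}^1\int\zeta q_s(\Delta'-\Delta)q'_s\,\rd\mu\,\rd s+\int_0^{1/2}\int\zeta q'_s(\Delta'-\Delta)q_s\,\rd\mu'\,\rd s\\
&+\int\zeta q_{1/2}\,q'_{1/2}\,(1-e^{-w})\,\rd\mu.
\end{align*}

\emph{Step 3: passage to the limit.} By Proposition~\ref{PropExh}, $w\to0$ in $C^\infty_{\mathrm{loc}}(\Omega)$. By \eqref{eq:diff} and \eqref{eq:wrough}, every sequence $\delta\to0^+$ has a subsequence along which $w/w(x)$ converges in $C^\infty_{\mathrm{loc}}(\Omega)$ to a function $v>0$ with $\Delta v=v$ and $v(x)=1$.

Since $\omega'=\omega-\ddb w$, we have $|(\Delta'-\Delta)f|\leq K|\ddb w||\ddb f|$ on $E$ for any smooth $f$. Using Lemma~\ref{LemCont}, along the subsequence we have
\begin{align*}
\zeta\,(\Delta'-\Delta)q'_s/w(x)&\longrightarrow\big\langle\ddb v,\ddb p_s(y,\cdot)\big\rangle&&\text{for}\quad 1/2\leq s\leq1,\\
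\zeta\,(\Delta'-\Delta)q_s/w(x)&\longrightarrow\big\langle\ddb v,\ddb p_{1-s}(x,\cdot)\big\rangle&&\text{for}\quad 0\leq s\leq1/2,\\
\zeta\,q'_{1/2}(1-e^{-w})/w(x)&\longrightarrow p_{1/2}(y,\cdot)\,v,
\end{align*}
locally uniformly on $\Omega$ and uniformly in $s$. By \eqref{eq:wrough} and \eqref{eq:qrough}, the left-hand sides are bounded by $Ke^{K\rho-\rho^2/K}$ outside a fixed compact set. The convergence is thus uniform on $\Omega$, and the limits vanish at infinity. The measures $q_s\mu$ and $q'_s\mu'$ have mass at most one, and $q'_s\mu'\to p_s(y,\cdot)\mu$ vaguely for each $s>0$. We conclude that $T_\delta/w(x)\to D_v(x,y)$ along the subsequence.

As the original sequence was arbitrary, Lemma~\ref{LemUniv} gives
$$\limsup_{\delta\to0^+}\frac{|T_\delta|}{w(x)}\leq Cp_1(x,x).$$
Together with \eqref{eq:Duhamel}, this proves the result with $C_0=2C$.
\end{proof}

Observe that the constants $K$, over which we have no control as $c\to\infty$, have disappeared from the leading term. We can now prove the key estimate, which resembles the logarithmic bound on state trajectories in \cite[Section 4.2]{AC}.

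\begin{theorem}\label{ThmKey}
Let $a<b$ and $x\in\Omega_a$, and suppose that $\sigma:=u_a(x)-u_b(x)\leq1$. Then
\begin{equation}\label{eq:stab}
\big|p_1^b(x,y)-p_1^a(x,y)\big|\leq C\sigma\,p_1^b(x,x)\qquad\text{for all}\quad y\in M,
\end{equation}
and consequently
\begin{equation}\label{eq:key}
\log(1/\sigma)\leq C\big(1+d_b(x,y)^2\big)\qquad\text{for all}\quad y\in\Omega_b\setminus\Omega_a.
\end{equation}
\end{theorem}

\begin{proof}
Recall that a continuous function on $[a,b]$ is nonincreasing if its upper right Dini derivative is nonpositive outside a finite set. The functions $c\mapsto u_c(x)$ and $c\mapsto p_1^c(x,y)$ are continuous, by Proposition~\ref{PropExh} and Lemma~\ref{LemCont}. The estimate of Proposition~\ref{PropDini} holds at every regular value $c\in[a,b)$ other than $\psi(y)$, being trivial when $c<\psi(y)$.

Taking $y=x$, we see that both functions $\pm\log p_1^c(x,x)+2C_0u_c(x)$ are nonincreasing in $c$. Hence
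$$p_1^c(x,x)\leq Q:=e^{2C_0}p_1^b(x,x)\qquad\text{for}\quad a\leq c\leq b.$$
For general $y$ it follows that both functions $\pm p_1^c(x,y)+C_0Q\,u_c(x)$ are nonincreasing, which gives \eqref{eq:stab}.

If $y\in\Omega_b\setminus\Omega_a$ then $p_1^a(x,y)=0$. By \eqref{eq:lower}, \eqref{eq:stab} and \eqref{eq:upper},
$$e^{-Cd_b(x,y)^2}\leq CV_b(x)\,p^b_1(x,y)\leq C\sigma V_b(x)\,p_1^b(x,x)\leq C\sigma,$$
and \eqref{eq:key} follows.
\end{proof}

\section{Completeness of the limit}\label{SecComplete}

We return to the function $u$ and the set $Z$ defined in \eqref{eq:limit}. In this section we prove our main result.

\begin{theorem}\label{ThmMain}
Let $M$ be a connected Stein manifold and let $\theta$ be a smooth closed semipositive $(1,1)$-form. Then $u$ is the largest subsolution on $M$. Either $Z=M$, or $Z$ is closed and pluripolar, and $\omega_c$ converges in $C^\infty_{\mathrm{loc}}(M\setminus Z)$ to a complete K\"ahler metric on $M\setminus Z$ which solves \eqref{eq:KE}. Moreover, the following are equivalent.
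\begin{enumerate}[(i)]
\item There is a Hermitian metric $\hat\omega$ on $M$, not necessarily complete, such that $\Ric(\hat\omega)\leq-\hat\omega+\theta$.
\item For every $x\in M$ there is a subsolution on $M$ which is finite at $x$.
\item There is a complete K\"ahler metric $\omega$ on $M$ such that $\Ric(\omega)=-\omega+\theta$.
\end{enumerate}
The metric in (iii) is unique.
\end{theorem}

Theorem~\ref{ThmKey} confines each ball $B_c(x,R)$ to a compact set which does not depend on $c$. The embedding $F$ is then bounded on that ball, and this turns out to control the whole metric there.

\begin{proposition}\label{PropBalls}
Let $x\notin Z$ and $R>0$. There exist constants $a$ and $K$ such that, for every $c\geq a+1$,
$$B_c(x,R)\subset\Omega_a\qquad\text{and}\qquad K^{-1}\eta\leq\omega_c\leq K\eta\quad\text{on}\quad B_c(x,R).$$
\end{proposition}

\begin{proof}
Let $C$ be the constant in \eqref{eq:key}. As $u(x)$ is finite, we may choose $a>\psi(x)$ such that
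$$u_a(x)-u(x)<\exp\big(-C(1+(R+1)^2)\big).$$
Since $u_c\geq u$, it follows from \eqref{eq:key} that $B_c(x,R+1)\subset\Omega_a$ for all $c>a$.

The components of $F$ are holomorphic, hence harmonic for $\omega_c$, and are bounded by $\sqrt a$ on $B_c(x,R+1)$. By (F2),
$$\tr_{\omega_c}\eta=\sum_{j=1}^N|\pa F_j|^2_{\omega_c}\leq CNa\qquad\text{on}\quad B_c(x,R),$$
which is the lower bound for $\omega_c$. For $c\geq a+1$ we also have $\omega_c^n/\eta^n=e^{u_c}\leq\max_{\overline\Omega_a}e^{u_{a+1}}$ on $\Omega_a$. Combined with the lower bound, this gives the upper bound.
\end{proof}

\begin{proposition}\label{PropComplete}
The set $Z$ is closed, and $u_c\to u$ in $C^\infty_{\mathrm{loc}}(M\setminus Z)$. If $Z\neq M$, then $\omega=\chi+\ddb u$ is a complete solution of \eqref{eq:KE} on $M\setminus Z$.
\end{proposition}

\begin{proof}
Let $x\notin Z$ and $R>0$, and take $a$ and $K$ from Proposition~\ref{PropBalls}. Since $\omega_c\leq K\eta$ on $B_c(x,R)$, any path from $x$ which leaves this ball has $\eta$-length at least $R/\sqrt K$. Hence the balls $B_c(x,R)$, for $c\geq a+1$, contain a fixed neighbourhood of $x$. On this neighbourhood $u_c\geq-n\log K$, so it does not meet $Z$. By Lemma~\ref{LemInterior} the convergence $u_c\to u$ is smooth there, and the limit solves \eqref{eq:MA}.

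Now let $\gamma$ be a compact path in $M\setminus Z$ which starts at $x$ and has $\omega$-length less than $R$. For all large $c$ its $\omega_c$-length is also less than $R$, so that it lies in $B_c(x,R)$. Letting $c\to\infty$, we deduce that $\gamma$ lies in the set
$$\{\psi\leq a\}\cap\{u\geq-n\log K\}.$$
As a decreasing limit of continuous functions, $u$ is upper semicontinuous, so this is a compact subset of $M\setminus Z$. Thus every ball of $\omega$ is relatively compact in $M\setminus Z$, and $\omega$ is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
The function $u$ is smooth off $Z$, and its upper semicontinuity makes it continuous at the points of $Z$. It is therefore a subsolution. Any subsolution lies below each $u_c$ by Lemma~\ref{LemComp}, so $u$ is the largest. After adding a local potential of $\chi$, the function $u$ is a decreasing limit of plurisubharmonic functions. As $M$ is connected, either $Z=M$ or $Z$ is pluripolar. With Proposition~\ref{PropComplete}, this proves the first part of the theorem.

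If (i) holds, then $\hat u=\log(\hat\omega^n/\eta^n)$ satisfies $\chi+\ddb\hat u=\theta-\Ric(\hat\omega)\geq\hat\omega$, and so is a finite subsolution. This gives (ii). If (ii) holds then $Z$ is empty, which gives (iii). Clearly (iii) implies (i), and uniqueness is part of Lemma~\ref{LemComp}.
\end{proof}

Since $u$ is the largest subsolution, neither the set $Z$ nor the limiting metric depends on the embedding $F$.

\begin{remark}[Incomplete initial metrics]
Let $\omega_0$ be any K\"ahler metric on $M$. The continuity equation $\omega(t)=\omega_0-t\Ric(\omega(t))$ of La Nave and Tian \cite{LT16} is \eqref{eq:KE} for $\omega(t)/t$, with $\theta=\omega_0/t$. Theorem~\ref{ThmMain} shows that if this equation has any solution at a time $T>0$, then it has a unique complete solution at every time $t\in(0,T]$, however incomplete $\omega_0$ may be. We do not prove the corresponding statement for the K\"ahler--Ricci flow, along which there need be no lower bound for the Ricci curvature.
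\end{remark}

\section{Examples}\label{SecExamples}

We finish by illustrating the theorem in the case $\theta=0$.

\begin{corollary}
A connected Stein manifold $M$ carries a complete K\"ahler metric with $\Ric(\omega)=-\omega$ in each of the following cases.
\begin{enumerate}[(a)]
\item There is a local biholomorphism from $M$ to a Hermitian manifold whose metric satisfies $\Ric(\hat\omega)\leq-\hat\omega$.
\item Bounded holomorphic functions on $M$ provide local coordinates at every point.
\item There is a K\"ahler metric on $M$, not necessarily complete, whose holomorphic sectional curvature has a negative upper bound.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (a) we pull back $\hat\omega$. In case (b), given $x$, we choose a holomorphic map $f\colon M\to\B$ which is nondegenerate at $x$. If $\omega_\B$ is the complete K\"ahler--Einstein metric of the ball, then $\log(f^*\omega_\B^n/\eta^n)$ is a subsolution which is finite at $x$. In case (c), Royden's Schwarz lemma \cite{Ro80} states that a complete K\"ahler metric with $\Ric(\omega)\geq-\omega$, on any open subset of $M$, dominates a fixed positive multiple of the given metric. Applying this to each $\omega_c$ shows that $Z$ is empty.
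\end{proof}

Case (b) contains the existence theorem of \cite{MY83} for bounded domains of holomorphy, and case (c) removes the completeness hypothesis from the existence theorem of \cite{Lee}.

\begin{example}
Suppose that $M=X\setminus D$ is Stein, where $X$ is a projective manifold and $D=\sum D_j$ has simple normal crossings. Suppose also that $K_X+D$ is big, and write $K_X+D\sim_{\mathbb{Q}}A+E$ with $A$ ample and $E$ effective. By the computation of Carlson and Griffiths \cite{CG72}, for a suitable smooth volume form $\nu$ on $X$, suitable metrics on the line bundles and small $\varepsilon>0$, the volume form
$$\Theta=\frac{\varepsilon|s_E|^2\,\nu}{\prod_j|s_{D_j}|^2\big(\log|s_{D_j}|^2\big)^2}$$
satisfies $\ddb\log\Theta>0$ and $(\ddb\log\Theta)^n\geq\Theta$ off $D\cup E$. Thus $\log(\Theta/\eta^n)$ is a subsolution, and $Z\subset E$. In particular, if the augmented base locus of $K_X+D$ is contained in $D$, then $M$ has a complete K\"ahler--Einstein metric. This does not require $K_X+D$ to be ample, or even nef.
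\end{example}

\begin{example}
The set $Z$ can be a nonempty proper subset of $M$. Consider the domain of holomorphy
$$M=\{(z_1,z_2)\in\C^2:|z_1|<1,\ |z_1z_2|<1\},$$
which contains the line $L=\{z_1=0\}$. The map $(z_1,z_1z_2)$ identifies $M\setminus L$ with the product of a punctured disc and a disc. The product of their Poincar\'e metrics is a complete K\"ahler--Einstein metric $\hat\omega$ on $M\setminus L$, and $\hat\omega^2$ is a constant multiple of
$$\big(\log|z_1|^2\big)^{-2}\big(1-|z_1z_2|^2\big)^{-2}\,\omega_E^2.$$
This tends to zero along $L$, so $\hat u=\log(\hat\omega^2/\eta^2)$ extends to a subsolution on $M$, and $u\geq\hat u$. On the other hand, Lemma~\ref{LemComp} applied on $M\setminus L$ gives $u\leq\hat u$ there. By continuity $u=\hat u$ on $M$. Hence $Z=L$, and the exhaustion has sent this line to infinity.
\end{example}

Finally, the Stein hypothesis cannot simply be omitted. For $n\geq2$ the punctured ball satisfies condition (i) of Theorem~\ref{ThmMain}. It has no complete K\"ahler--Einstein metric, since by \cite{MY83} a bounded domain with such a metric is a domain of holomorphy.

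\section*{Appendix -- Local estimates}
\setcounter{definition}{0}
\renewcommand{\thedefinition}{A.\arabic{definition}}

Both of the following lemmas are standard; the second goes back to \cite{CY80}.

\begin{lemma}\label{LemInterior}
Let $\omega$ solve \eqref{eq:KE} on $\B$, with $\omega\geq\kappa\omega_E$ for some $\kappa>0$. Then $\omega$ and its derivatives of each order are bounded on $\frac12\B$, in terms only of $n$, $\kappa$, the order, and bounds for $\theta$ and its derivatives.
\end{lemma}

\begin{proof}
The function $f=\log(\omega^n/\omega_E^n)$ satisfies $\ddb f=\omega-\theta$, and hence $\tr_{\omega_E}\ddb f\geq ne^{f/n}-K$. At a maximum point of $f+2n\log(9/16-|\xi|^2)$ on $\frac34\B$, this gives $e^{f/n}(9/16-|\xi|^2)^2\leq K$. Thus $f\leq K$ on $\frac23\B$, and so $\kappa\omega_E\leq\omega\leq K\omega_E$ there.

In particular $f$ is bounded and has bounded Laplacian, so it is bounded in $C^1$ on a smaller ball. Write $\theta=\ddb\phi$, with $\phi$ controlled by $\theta$. Then $(\ddb(f+\phi))^n=e^f\omega_E^n$. The complex Evans--Krylov theorem, in the form of Wang \cite{Wa12}, gives an interior $C^{2,\alpha}$ estimate for bounded plurisubharmonic solutions with bounded Laplacian and positive H\"older right-hand side. Schauder estimates give the higher derivatives.
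\end{proof}

\begin{lemma}\label{LemCharts}
Let $c$ be a regular value of $\psi$. Every $x\in\Omega_c$ is the centre of a holomorphic chart $\B\to\Omega_c$ in which, with $r=c-\psi(x)$ and with constants independent of $x$, the following hold.
\begin{enumerate}[(i)]
\item We have $r/2\leq c-\psi\leq2r$ and $K^{-1}\omega_E\leq\beta_c\leq K\omega_E$.
\item The functions $\rho_c+\log r$ and $\log\big(\eta^n/(r^{n+1}\omega_E^n)\big)$, and any fixed smooth function or form on $M$, are bounded together with their derivatives of each order.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness we may suppose that $r$ is small, so that $|\pa\psi(x)|$ is bounded away from zero. Take coordinates $z=(z_1,z')$ from a fixed finite atlas near $\pa\Omega_c$, translated and rotated so that $x=0$ and $\pa\psi(x)$ is a multiple of $\rd z_1$. For a small fixed $\varepsilon>0$, define the chart by
$$z=\varepsilon\big(r\xi_1,\sqrt r\,\xi'\big),\qquad \xi\in\B.$$
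By Taylor's theorem, $(\psi-\psi(x))/r$ is $O(\varepsilon)$ and has bounded derivatives of each order in $\xi$. The squared Jacobian of the chart is $\varepsilon^{2n}r^{n+1}$. This proves everything except the lower bound for $\beta_c$. For that, note that $\eta/r\geq K^{-1}\ddb|\xi'|^2$, while $\pa\psi/r$ has bounded coefficients, of which the coefficient of $\rd\xi_1$ is bounded away from zero. The two terms of $\beta_c$ together therefore dominate $K^{-1}\omega_E$.
\end{proof}

\end{document}
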